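\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remarks}[lemma]{Remarks}
\let\eps=\varepsilon
\def\R{{\bf R}}
\def\E{{\cal E}}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\head#1{\bigskip\noindent{\bf #1}}
\def\pf{\noindent{\bf Proof.} }
\def\qd{\hfill$\Box$\medskip}

\title{\bf The Structural Closure of Quasilinear Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In space dimension $N\ge3$ we determine all limits of quasilinear diffusion equations
$D_tu-\nabla\cdot\gamma_n(x,u,\nabla u)=h$, with $\gamma_n$ monotone in the gradient and
with no bound uniform in $n$. Each of these equations dissipates the Choquet integral of any
finite family of its solutions with respect to any submodular set function. We prove that
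this property, together with the stationarity of constants, characterizes the limit
operators. Every sequence of equations has a weakly convergent subsequence. The weak limits,
which may have long memory, are exactly the averages of flows with that property over one
hidden variable. All of them are already attained by isotropic heat equations
$D_tu-\nabla\cdot(a_n(x,u)\nabla u)=h$.

We also determine the closure of monotone diffusions, and the Mosco-closure of convex
integral functionals of the gradient. The latter result is the nonlinear counterpart of a
theorem of Camar-Eddine and Seppecher. Finally we show that, for each $k$, the Choquet
inequalities among $k$ solutions do not suffice. In particular there are completely accretive
operators, and nonlinear Dirichlet forms, that lie outside the respective closures.
\end{abstract}

\noindent{\bf Keywords:} Structural compactness, Semi-monotone operators,
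Quasilinear parabolic PDEs, Long memory, Submodular functions, Nonlinear Dirichlet forms.

\medskip
\noindent{\bf AMS Classification (2020):} 35B27, 35K59, 47H06, 47H20, 49J45.

\section{Introduction}

This paper identifies the evolutions that can be approximated by scalar quasilinear
diffusion equations, when the constitutive law is allowed to vary arbitrarily.

\head{The closure problem.}
Let $\Omega$ be a bounded Lipschitz domain of $\R^N$, and consider the equations
\begin{equation}\label{pde}
D_tu_n-\nabla\cdot\gamma_n(x,u_n,\nabla u_n)=h\qquad\text{in }\Omega\times{}]0,T[,
\end{equation}
with no flux across the boundary. Each $\gamma_n$ is monotone in the gradient and vanishes
with it. These are the basic examples of the {\it semi-monotone\/} flows studied by Visintin
\cite{Vi}. He calls a class of problems {\it structurally compact\/} if sequences of
operators have convergent subsequences, and {\it structurally stable\/} if solutions then
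converge to solutions. He approaches both properties via Fitzpatrick's representative
functions \cite{Fi} and $\Gamma$-convergence, under uniform conditions of coerciveness and
growth. One of his concerns is whether long memory may arise in the limit.

Two questions are left open there. Which operators actually occur as limits? And what
happens if the perturbations are arbitrary, that is, if no uniform bound is assumed?
For linear symmetric diffusion the limit energies are known: for $N\ge3$ they are the
Dirichlet forms that vanish on constants, by results of Mosco \cite{Mo} and of Camar-Eddine
and Seppecher \cite{CS}. The natural nonlinear guesses would be the order-preserving
$L^1$-contraction semigroups, the completely accretive operators of \cite{BC}, and the
nonlinear Dirichlet forms of \cite{CG}. Each of these notions compares {\it two\/} solutions.
We shall see that all three classes are too large, and we shall find the right ones.

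\head{Inequalities among several solutions.}
Let $\phi$ be a submodular function of the subsets of $\{1,\dots,k\}$, and
$\wh\phi:\R^k\to\R$ be its Choquet integral, see \eqref{choquet}. If $u_1,\dots,u_k$ solve
one and the same equation of the form \eqref{pde} with $h=0$, then
\begin{equation}\label{decay}
t\mapsto\int_\Omega\wh\phi\big(u_1(x,t),\dots,u_k(x,t)\big)\,dx\quad\text{is nonincreasing.}
\end{equation}
For $k=1$ this is conservation of mass, and for $k=2$ it is the $L^1$-comparison principle.
We call an operator {\it submodular\/} if it fulfills the resolvent form of \eqref{decay}
for all $k$ and $\phi$, and if constants are stationary.

\head{Results.} Let $N\ge3$.

(i) The limits in the resolvent sense of the operators
$-\nabla\cdot\gamma_n(x,u,\nabla u)$ are exactly the submodular operators. Laws of the form
$a_n(x,u)\nabla u$, with $a_n$ smooth, scalar and positive, suffice to attain all of them.
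Laws independent of $u$ give exactly those submodular operators that are invariant under
the addition of constants (Theorem~\ref{main}).

(ii) The Mosco-limits of convex functionals $\int_\Omega j_n(x,\nabla u)\,dx$ are
characterized by a contraction property under all maps $\R^k\to\R^k$ with doubly
substochastic Jacobian (Theorem~\ref{mosco}).

(iii) Let the initial datum vanish. Any sequence of equations \eqref{pde} has a subsequence
along which, for every $h$, $u_n$ converges weakly to $\int_0^1w\,d\zeta$. Here
$w(x,\zeta,t)$ solves $D_tw+A(w)\ni h$, and $A$ is a submodular operator on
$\Omega\times{}]0,1[$ that does not depend on $h$. Every such $A$ occurs
(Theorem~\ref{compact}). This describes all the nonlocal and memory effects that
quasilinear diffusion can generate.

(iv) For every $k$ there is a Lipschitz-continuous operator that fulfills all the
inequalities \eqref{decay} with $k$ solutions, but whose flow is not even a weak limit of
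diffusions (Theorem~\ref{infinite}).

\head{The method.}
We do not compute any homogenized limit. As resolvents are contractions, it suffices to
reproduce approximately a finite number $k$ of pairs from the graph of the given operator.
These pairs define a system of forces in the space $\R^k$ of values. By the Hahn-Banach
theorem, the submodular inequalities allow one to balance these forces, up to a small error,
by a finite network of nonlinear resistors. For $N\ge3$ this network can be drawn in
$\Omega$. The Fitzpatrick function, localized by truncation, then bounds the distance
between the network and a uniformly elliptic equation.

\head{Plan of work.}
Section~\ref{sec.sub} introduces submodular operators. In Section~\ref{sec.diff} we show
that diffusions are submodular, and derive the error estimate. Networks are constructed in
Section~\ref{sec.net}, and are turned into differential operators in
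Section~\ref{sec.real}. Statements (i) and (ii) are proved in Section~\ref{sec.clos},
statement (iii) in Section~\ref{sec.mem}, and statement (iv) in Section~\ref{sec.inf}.

\head{A look at the literature.}
Under uniform ellipticity, growth and continuity in $u$, the theory of $G$-convergence
provides a limit equation of the same local form, see e.g.\ \cite{CDD}, \cite{Pa}.
Without such bounds nonlocal terms and memory may appear. This was found by Khruslov and
his school, see \cite{MK}; see also \cite{Ta} for memory effects, and \cite{BB} for a
nonlinear nonlocal example. The closest work is \cite{CS}, which concerns quadratic energies
and rests on the representation of Dirichlet forms by two-point interactions.
We know of no previous description of the closure for nonlinear laws.

The convexity of the Choquet integral of a submodular function is classical, see \cite{Lo}.
The functions of Lemma~\ref{families}(ii) are the $L^\natural$-convex functions of
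\cite{Mu}, and the matrices in \eqref{hyper} appear in \cite{WB}. Contraction properties
that involve several functions were introduced for $p$-energies in \cite{KS}.
Our duality has two precedents. One is the duality between networks with hidden variables
and so-called fractional polymorphisms in discrete optimization \cite{CCJ}, from which the
use of Farkas' lemma in Section~\ref{sec.inf} is taken. The other is the duality for webs of
cables \cite{BMMS}. \v{Z}ivn\'y, Cohen and Jeavons \cite{ZCJ} proved that submodular
functions of two variables do not generate all submodular functions by summation and
partial minimization. Lemma~\ref{plane} extends this to any bounded number of variables.

\section{Submodular functions and submodular operators}\label{sec.sub}

In this section we define our class of operators, and derive two families of inequalities
from the definition.

\head{The Choquet integral.}
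Let $I$ be a finite set. All set functions will be assumed to vanish at $\emptyset$, and we
write $S+i$ for $S\cup\{i\}$. A function $\phi:2^I\to\R$ is {\it submodular\/} if
$\phi(S\cup S')+\phi(S\cap S')\le\phi(S)+\phi(S')$ for all $S,S'$. Equivalently, each
{\it increment\/} $\phi(S+i)-\phi(S)$, $i\notin S$, does not increase when an element
$j\ne i$ is added to $S$. For $y\in\R^I$ and any $M\ge\max|y_i|$ we set
\begin{equation}\label{choquet}
\wh\phi(y)=\int_{-M}^M\phi(\{i:y_i>s\})\,ds-M\phi(I).
\end{equation}
This function is continuous, piecewise linear and positively homogeneous, and
$\wh\phi(1_S)=\phi(S)$. Where the coordinates are distinct,
$\partial_i\wh\phi(y)=\phi(S+i)-\phi(S)$ with $S=\{j:y_j>y_i\}$. For submodular $\phi$, the
gradient therefore jumps across $\{y_i=y_j\}$ by a nonnegative multiple of $e_i-e_j$. Thus
\begin{equation}\label{hess}
D^2\wh\phi=\sum_{i<j}(e_i-e_j)\otimes(e_i-e_j)\,\mu_{ij},
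\end{equation}
where $\mu_{ij}\ge0$ has bounded density with respect to the surface measure of
$\{y_i=y_j\}$. In particular $\wh\phi$ is convex, hence subadditive.

\begin{lemma}\label{chains}
Let $I$ be the disjoint union of linearly ordered blocks $I_1,\dots,I_p$. Let
$\psi:\prod_j\{0,\dots,|I_j|\}\to\R$ vanish at $0$, and have nonpositive mixed second
differences with respect to any two distinct variables. Then there exists a submodular
$\phi:2^I\to\R$ such that $\phi(S)=\psi(|S\cap I_1|,\dots,|S\cap I_p|)$ whenever each
$S\cap I_j$ is an upper segment of $I_j$.
\end{lemma}

\pf Let $\nu(S)$ be the number of pairs $\alpha<\beta$ in a common block such that
$\alpha\in S$ and $\beta\notin S$. It vanishes on the sets in question. Its mixed second
difference equals $-1$ for two elements of one block, and $0$ for elements of different
blocks. So $\psi(|S\cap I_1|,\dots,|S\cap I_p|)+C\nu(S)$ is submodular for large $C$. \qd

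\head{Submodular operators.}
Let $(X,m)$ be a finite measure space. We identify multi-valued operators in $L^1(X)$ with
their graphs. Given pairs $(u_i,u_i^*)$, $i=1,\dots,k$, we write $U=(u_1,\dots,u_k)$ and
$U^*=(u_1^*,\dots,u_k^*)$. We say that $A$ is {\it submodular\/} if
\begin{gather}
{\rm Id}+A\text{ is onto, and }0\in A(c)\text{ for every constant }c,\label{S1}\\
\int_X\wh\phi(U)\,dm\le\int_X\wh\phi(U+\lambda U^*)\,dm,\label{S2}
\end{gather}
the latter for all $k$, all submodular $\phi$ on $\{1,\dots,k\}$, all $(u_i,u_i^*)\in A$ and
all $\lambda>0$. We say that $A$ is {\it invariant\/} if $A(u+c)=A(u)$ for all $u$ and all
constants $c$.

The function $(y_1-y_2)^+$ is of the form $\wh\phi$. A submodular operator is therefore
m-accretive, and its resolvents $({\rm Id}+\lambda A)^{-1}$ are order-preserving
contractions of $L^1(X)$. As they fix constants, they do not increase the $L^\infty$-norm.

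We recall some facts on m-accretive operators in a Banach space $E$, see
\cite[Chap.~4]{Ba}. If $u^0\in\overline{{\rm dom}\,A}$ and $h\in L^1(0,T;E)$, the implicit
Euler scheme for
\begin{equation}\label{flow}
D_tu+A(u)\ni h,\qquad u(0)=u^0
\end{equation}
converges uniformly to the {\it mild solution.\/} This is a nonexpansive function of
$(u^0,h)\in E\times L^1(0,T;E)$. We write $A_n\to A$ if
$({\rm Id}+A_n)^{-1}f\to({\rm Id}+A)^{-1}f$ for every $f\in E$. In this case mild solutions
with convergent data converge in $C^0([0,T];E)$. We denote by $S_Ah$ the solution of
\eqref{flow} with $u^0=0$.

Let $A$ be submodular, and $u_1,\dots,u_k$ be mild solutions with sources
$H=(h_1,\dots,h_k)$. Applying \eqref{S2} and subadditivity at each step of the Euler scheme,
we get
\begin{equation}\label{flowineq}
\int_X\wh\phi(U(t))\,dm\le\int_X\wh\phi(U(0))\,dm+\int_0^t\!\!\int_X\wh\phi(H)\,dm\,ds.
\end{equation}

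\begin{lemma}\label{families}
Let $A$ be submodular, $(u_i,u_i^*)\in A$ be bounded functions ($i=1,\dots,k$), and
$\lambda>0$. Let $M$ exceed the $L^\infty$-norms of all $u_i$ and $u_i+\lambda u_i^*$. Then
\begin{equation}\label{Psi}
\int_X\Psi(U)\,dm\le\int_X\Psi(U+\lambda U^*)\,dm
\end{equation}
in each of the following cases:

(i) $\Psi(y)=\int_{-M}^M\psi_s(\{i:y_i>s\})\,ds$, where each $\psi_s$ is submodular on
$\{1,\dots,k\}$ and the increments of $\psi_s$ are bounded nondecreasing functions of $s$;

(ii) $A$ is invariant, $\Psi\in C^2(\R^k)$, $\partial_{ij}\Psi\le0$ for $i\ne j$, and
$\sum_j\partial_{ij}\Psi\ge0$ for all $i$.
\end{lemma}

\pf (i) Let $c_1<\dots<c_L$ divide $]-M,M[$ into equal intervals. On each interval we
replace $\psi_s$ by its value at the midpoint. By monotonicity in $s$, this changes $\Psi$
uniformly by $O(1/L)$. Now $\psi_s(S)=\psi(S,l(s))$, where $l(s)$ is the number of constants
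$c_l$ that exceed $s$, and $\psi$ has nonpositive mixed differences. We apply
Lemma~\ref{chains} with the blocks $\{1\},\dots,\{k\},\{c_1,\dots,c_L\}$. By
\eqref{choquet}, the modified $\Psi(y)$ and $\wh\phi(y,c_1,\dots,c_L)$ differ by a constant.
We use \eqref{S2} for the pairs $(u_i,u_i^*)$ and $(c_l,0)$, and let $L\to\infty$.

(ii) We may assume that $\Psi(0)=0$. Let $u_0=u_0^*=0$ and $y_0=0$. Fix $\eps\in{}]0,1[$ and
an integer $L$. We apply Lemma~\ref{chains} to the blocks $I_j=\{(j,l):|l|\le L\}$,
$j=0,\dots,k$, and to
\[
\psi(n_0,\dots,n_k)=\Psi\big(\eps(n_1-n_0),\dots,\eps(n_k-n_0)\big).
\]
Let $y\in[-M,M]^k$, and $n_j(s)$ be the number of indices $l$ with $|l|\le L$ and
$y_j+\eps l>s$. Then
\[
\wh\phi\big((y_j+\eps l)_{j,l}\big)=\int_\R\psi(n_0(s),\dots,n_k(s))\,ds.
\]
The integrand is bounded independently of $L$ and $\eps$. It vanishes for $|s|>\eps L+M$,
and equals $\Psi(y)+O(\eps)$ for $|s|<\eps L-M$. We use \eqref{S2} for the pairs
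$(u_j+\eps l,u_j^*)\in A$, divide by $2\eps L$, and let first $L\to\infty$ and then
$\eps\to0$. \qd

\section{Semi-monotone diffusions}\label{sec.diff}

In this section we prove that the submodular inequalities are necessary, and estimate the
resolvent by means of the Fitzpatrick function.

\head{Admissible laws.}
A mapping $\gamma:\Omega\times\R\times\R^N\to\R^N$, measurable in $x$, will be called
{\it admissible\/} if $\gamma(x,s,0)=0$ and, for some constant $C$ and all arguments,
\begin{equation}\label{adm}
\begin{split}
&(\gamma(x,s,\xi)-\gamma(x,s,\xi'))\cdot(\xi-\xi')\ge C^{-1}|\xi-\xi'|^2,\\
&|\gamma(x,s,\xi)-\gamma(x,s',\xi')|\le C|\xi-\xi'|+C|s-s'|(1+|\xi|).
\end{split}
\end{equation}
The constant depends on $\gamma$, and is never assumed to be bounded along a sequence.
We call $\gamma$ a {\it heat law\/} if moreover $\gamma(x,s,\xi)=a(x,s)\xi$ with a scalar
$a\in C^\infty(\overline\Omega\times\R)$.

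For $J\in L^2(\Omega)^N$, the equation $-\nabla\cdot J=u^*$ will always mean that
$\int_\Omega J\cdot\nabla v=\int_\Omega u^*v$ for all $v\in H^1(\Omega)$. We define
$A_\gamma$ as the closure in $L^1(\Omega)^2$ of the set of pairs of bounded functions
$(u,u^*)$ such that
\begin{equation}\label{weak}
u\in H^1(\Omega),\qquad-\nabla\cdot\gamma(x,u,\nabla u)=u^*.
\end{equation}
Solutions of \eqref{pde} are understood as mild solutions for $A_{\gamma_n}$. For
square-integrable data these are the usual weak solutions.

\begin{proposition}\label{necess}
If $\gamma$ is admissible, then $A_\gamma$ is submodular. It is invariant if $\gamma$ does
not depend on $s$.
\end{proposition}

\pf Let the pairs $(u_i,u_i^*)$ fulfill \eqref{weak}, and set
$J_i=\gamma(x,u_i,\nabla u_i)$. Let $\Psi_\eta$ be the mollification of $\wh\phi$ with
radius $\eta$. By \eqref{hess}, its Hessian is
$\sum_{i<j}b_{ij}\,(e_i-e_j)\otimes(e_i-e_j)$, where $0\le b_{ij}\le C/\eta$, and
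$b_{ij}(y)=0$ if $|y_i-y_j|>2\eta$. Testing the $i$th equation by
$\partial_i\Psi_\eta(U)$ and using \eqref{adm}, we get
\[
\begin{split}
\int_\Omega U^*\cdot\nabla\Psi_\eta(U)
&=\sum_{i<j}\int_\Omega b_{ij}(U)\,(J_i-J_j)\cdot\nabla(u_i-u_j)\\
&\ge-C\sum_{i<j}\int_{\{0<|u_i-u_j|\le2\eta\}}(1+|\nabla u_j|)\,|\nabla(u_i-u_j)|.
\end{split}
\]
The last term vanishes as $\eta\to0$. By convexity,
$\Psi_\eta(U+\lambda U^*)\ge\Psi_\eta(U)+\lambda U^*\cdot\nabla\Psi_\eta(U)$.
This yields \eqref{S2}, which then extends to the closure.

For $f\in L^\infty(\Omega)$, the equation $u-\nabla\cdot\gamma(x,u,\nabla u)=f$ has a
solution in $H^1(\Omega)$, by the Leray-Lions theorem \cite[Chap.~2]{Li}. Testing by
$(\pm u-\|f\|_\infty)^+$ shows that $u$ is bounded. So ${\rm Id}+A_\gamma$ has dense range.
As $A_\gamma$ is closed and accretive, this range is the whole of $L^1(\Omega)$. The
remaining assertions are clear. \qd

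\head{A local use of the Fitzpatrick function.}
For $p,q\in\R^N$ let us set
\[
G_\gamma(x,s;p,q)=\sup_{\xi\in\R^N}\,(q-\gamma(x,s,\xi))\cdot(\xi-p)\ \ge0.
\]
This is the Fitzpatrick function \cite{Fi} of $\gamma(x,s,\cdot)$, minus $p\cdot q$.
If $\gamma(x,s,\cdot)$ is strongly monotone with constant $\kappa$, Young's inequality gives
\begin{equation}\label{gap}
G_\gamma(x,s;p,q)\le|q-\gamma(x,s,p)|^2/(4\kappa).
\end{equation}
As in \cite{Vi}, we freeze the parameter $s$ at the value of the trial function.

\begin{lemma}\label{fitz}
Let $\gamma$ be admissible, $\wt u$ be Lipschitz-continuous, $\wt u^*$ be bounded, and
$-\nabla\cdot J=\wt u^*$. Assume that, for some $\eta>0$,
\begin{equation}\label{band}
\gamma(x,s,\cdot)=\gamma(x,\wt u(x),\cdot)\qquad\text{whenever }|s-\wt u(x)|<\eta.
\end{equation}
Then $w=({\rm Id}+A_\gamma)^{-1}(\wt u+\wt u^*)-\wt u$ fulfills
\[
\int_\Omega\min\{w^2,\eta|w|\}\,dx\le\int_\Omega G_\gamma(x,\wt u;\nabla\wt u,J)\,dx.
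\]
\end{lemma}

\pf The function $v=\wt u+w$ belongs to $H^1(\Omega)$, and
$w=-\nabla\cdot(J-\gamma(x,v,\nabla v))$. We test by the truncation of $w$ at the levels
$\pm\eta$. By \eqref{band},
\[
\int_\Omega\min\{w^2,\eta|w|\}
=\int_{\{|w|<\eta\}}(J-\gamma(x,\wt u,\nabla v))\cdot(\nabla v-\nabla\wt u).
\]
The last integrand does not exceed $G_\gamma(x,\wt u;\nabla\wt u,J)$. \qd

\section{Networks and duality}\label{sec.net}

In this section we approximate any finite part of the graph of a submodular operator by a
finite network. The integer $k$ is fixed.

\head{Elements.}
Let ${\cal M}$ be the space of finitely supported $\R^k$-valued measures on $\R^k$, with the
norm of total variation. Its dual is the space of all bounded fields $\Phi:\R^k\to\R^k$.
For $y,z\in\R^k$ we write $d=z-y$. We single out three kinds of {\it elements\/} of
${\cal M}$.

\smallskip
(E1) $f(\delta_z-\delta_y)$, with $f_i=d_i$ for $i\in B$ and $f_i=0$ otherwise. Here $B$ is
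any set of indices such that $(y_i-y_j)(z_i-z_j)>0$ whenever $i\in B$ and $j\notin B$.

(E2) $f(\delta_z-\delta_y)$, with $f_i=\beta(d_i)$. Here $\beta:\R\to\R$ is any
nondecreasing Lipschitz-continuous function with $\beta(0)=0$.

(E3) $\sum_{l=1}^n(y^l-y^{l-1})\,\delta_{y^l}$, for any points $y^0,\dots,y^n=y^0$.

\smallskip\noindent
These will respectively describe a wire that conducts only in a moving range of
temperatures, a nonlinear resistor, and a loop with convection. We denote the family (E1)
by $\E_{\rm heat}$, the family (E2) by $\E_{\rm grad}$, and the union of (E2) and (E3) by
$\E_{\rm mon}$.

Let $\E$ be one of these families. A bounded field $\Phi$ is {\it dual\/} to $\E$ if
$\langle\nu,\Phi\rangle\ge0$ for all $\nu\in\E$. A pair $(U,U^*)$ of elements of
$L^\infty(\Omega)^k$ is {\it compatible\/} with $\E$ if
\begin{equation}\label{compat}
\int_\Omega\ \sup_{|y-U(x)|<\eps}U^*(x)\cdot\Phi(y)\,dx\ge0
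\qquad\forall\eps>0,\ \forall\Phi\text{ dual to }\E.
\end{equation}
The supremum is lower semicontinuous as a function of $(U(x),U^*(x))$, so the integrand is
measurable.

\begin{lemma}\label{dual}
(i) If $\Phi$ is dual to $\E_{\rm heat}$ and $M>0$, then $\Phi=\nabla\Psi$ a.e.\ in
$]-M,M[^k$, for a function $\Psi$ as in Lemma~\ref{families}(i).

(ii) If $\Phi$ is dual to $\E_{\rm grad}$, then every mollification $\Phi^\eps$ of $\Phi$
fulfills
\begin{equation}\label{hyper}
\partial_j\Phi^\eps_i\le0\ \ (i\ne j),\qquad
\sum_j\partial_j\Phi^\eps_i\ge0,\qquad\sum_i\partial_j\Phi^\eps_i\ge0.
\end{equation}
If $\Phi$ is dual to $\E_{\rm mon}$, then moreover $\Phi^\eps$ is a gradient.
\end{lemma}

\pf (i) For $i\notin S$, let $O_{i,S}$ be the set of points $y$ such that $y_j>y_i$ for
$j\in S$ and $y_j<y_i$ for $j\notin S+i$. For $y,z\in O_{i,S}$ we may take $B=\{i\}$, so that
$(z_i-y_i)(\Phi_i(z)-\Phi_i(y))\ge0$. The function
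\[
b_{i,S}(s)=\inf\{\Phi_i(z):z\in O_{i,S},\ z_i>s\}
\]
is bounded, nondecreasing and right-continuous, and
\begin{equation}\label{sandwich}
b_{i,S}(y_i-)\le\Phi_i(y)\le b_{i,S}(y_i)\qquad\forall y\in O_{i,S}.
\end{equation}
Let $s$ be a point of continuity of all these functions, and $i,j\notin S$ be distinct.
We choose $y^0$ with $y^0_i=y^0_j=s$, with the coordinates in $S$ above $s$, and with the
other ones below $s$. Let $v=v_ie_i+v_je_j$ with $v_i>v_j$. For small $t>0$,
\[
z=y^0+tv\in O_{i,S}\cap O_{j,S+i},\qquad y=y^0-tv\in O_{i,S+j}\cap O_{j,S}.
\]
We use (E1) with $B=\{i,j\}$, divide by $2t$ and let $t\to0$. This yields
\[
v_i\,[b_{i,S}(s)-b_{i,S+j}(s)]-v_j\,[b_{j,S}(s)-b_{j,S+i}(s)]\ge0.
\]
As $v_i>v_j$ are arbitrary real numbers, the two brackets are equal and nonnegative. By
right-continuity this holds for every $s$.

The equality of the brackets means that the numbers $b_{i,S}(s)$ are the increments of a set
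function $\psi_s$. Their sign means that $\psi_s$ is submodular. The corresponding function
$\Psi$ is Lipschitz-continuous, and $\partial_i\Psi(y)=b_{i,S}(y_i)$ a.e.\ in
$O_{i,S}\cap{}]-M,M[^k$. We conclude by \eqref{sandwich}.

(ii) The choice $\beta={\rm Id}$ shows that $\Phi$ is monotone, hence continuous a.e.\ and
measurable. The families (E2) and (E3) are invariant under translations of $\R^k$, so
$\Phi^\eps$ is also dual. Letting $z\to y$ and rescaling $\beta$, we get
$f\cdot(D\Phi^\eps)d\ge0$ whenever $f_i=\beta(d_i)$ with $\beta$ as in (E2).

This inequality extends to all $f,d$ such that the points $(d_i,f_i)$ and $(0,0)$ form a
monotone subset of the plane. Indeed, for $t>0$ the points $(d_i+tf_i,f_i)$ then lie on the
graph of such a $\beta$. The choices $(d,f)=(e_j,-e_i)$, $({\bf 1},e_i)$ and
$(e_j,{\bf 1})$, with ${\bf 1}=(1,\dots,1)$, give \eqref{hyper}.
Finally, duality to (E3) is cyclical monotonicity, and a smooth cyclically monotone field is
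a gradient. \qd

\begin{proposition}\label{compatible}
Let $A$ be a submodular operator in $L^1(\Omega)$, and $(u_i,u_i^*)\in A$ be bounded
functions. Then $(U,U^*)$ is compatible with $\E_{\rm heat}$. If $A$ is invariant, it is
also compatible with $\E_{\rm mon}$.
\end{proposition}

\pf Let $\Phi$ be dual to $\E_{\rm heat}$, $M>\|U\|_\infty+\eps$, and $\Psi$ be given by
Lemma~\ref{dual}(i). If $\lambda\|U^*\|_\infty<\eps$, the integrand of \eqref{compat} is not
less than $[\Psi(U+\lambda U^*)-\Psi(U)]/\lambda$, as one sees by mollifying $\Psi$. So
\eqref{compat} follows from Lemma~\ref{families}(i).

Let now $A$ be invariant and $\Phi$ be dual to $\E_{\rm mon}$. We mollify $\Phi$ with radius
$\eps$. Then $\Phi^\eps=\nabla\Psi$ with $\Psi$ as in Lemma~\ref{families}(ii). Letting
$\lambda\to0$ in \eqref{Psi}, we get
\begin{equation}\label{smoothcompat}
\int_\Omega U^*\cdot\Phi^\eps(U)\,dx\ge0,
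\end{equation}
which entails \eqref{compat}. \qd

An {\it $\E$-network\/} is a finite family of disjoint closed boxes $Q_\alpha\subset\Omega$,
each with a {\it value\/} $y_\alpha\in\R^k$ and a {\it force\/} $F_\alpha\in\R^k$, such that
$\sum_\alpha F_\alpha\delta_{y_\alpha}$ is a finite combination of elements of $\E$ with
positive coefficients. With any family of boxes, values and forces we associate the step
functions
\[
U^\flat=\sum_\alpha y_\alpha1_{Q_\alpha},\qquad
U^\sharp=\sum_\alpha F_\alpha1_{Q_\alpha}/|Q_\alpha|.
\]

\begin{proposition}\label{network}
If $(U,U^*)$ is compatible with $\E$, then there exist $\E$-networks for which
$\|U-U^\flat\|_1+\|U^*-U^\sharp\|_1$ is arbitrarily small.
\end{proposition}

\pf Fix $\eps\in{}]0,1[$; below $C$ does not depend on $\eps$. We start from any family of
disjoint boxes, values and forces such that $\|U-U^\flat\|_1\le\eps^2$ and
$\|U^*-U^\sharp\|_1\le\eps$. Let ${\cal N}\subset{\cal M}$ be the convex set of the measures
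$\sum_\alpha F_\alpha\mu_\alpha$, where each $\mu_\alpha$ is a finitely supported
probability on the open ball $B(y_\alpha,2\eps)$. Let ${\cal K}$ be the convex cone
generated by $\E$, and $\rho$ be the distance between ${\cal N}$ and ${\cal K}$.

We claim that $\rho\le C\eps$. If $\rho>0$, the Hahn-Banach theorem provides a field $\Phi$
with $|\Phi|\le1$ and $\langle\nu'-\nu,\Phi\rangle\ge\rho$ for all $\nu'\in{\cal K}$ and
$\nu\in{\cal N}$. As ${\cal K}$ is a cone, $\Phi$ is dual to $\E$. By \eqref{compat},
\[
\begin{split}
-\rho\ge\sup_{\nu\in{\cal N}}\langle\nu,\Phi\rangle
&=\int_\Omega\ \sup_{|y-U^\flat|<2\eps}U^\sharp\cdot\Phi(y)\,dx\\
&\ge-\|U^*-U^\sharp\|_1-2\|U^*\|_\infty\,\big|\{|U-U^\flat|\ge\eps\}\big|\ge-C\eps.
\end{split}
\]

Thus there are $\nu=\sum_\alpha F_\alpha\mu_\alpha\in{\cal N}$ and $\nu'\in{\cal K}$ with
$\|\nu'-\nu\|\le(C+1)\eps$. We cut each $Q_\alpha$ into slabs, one for each atom of
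$\mu_\alpha$. The slab takes that atom as its value, and the corresponding fraction of the
volume and of the force. We shrink the slabs slightly, so that they are disjoint. Finally
we place each atom of $\nu'-\nu$ on a new box, with its position as value and its mass as
force. This is an $\E$-network. If the shrinking is slight and the new boxes are small, then
$U^\flat$ and $U^\sharp$ have changed by $O(\eps)$ in $L^1$. \qd

\section{From networks to differential operators}\label{sec.real}

In this section we draw a network inside $\Omega$. This is the only step that needs
$N\ge3$.

\begin{proposition}\label{realize}
Let $N\ge3$, let $(U,U^*)$ be compatible with $\E$, and $\eps>0$. Then there exists an
admissible $\gamma$ such that
\begin{equation}\label{fit}
\|({\rm Id}+A_\gamma)^{-1}(u_i+u_i^*)-u_i\|_1\le\eps\qquad(i=1,\dots,k).
\end{equation}
For $\E=\E_{\rm heat}$ it is a heat law. For $\E=\E_{\rm mon}$ it does not depend on $s$.
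For $\E=\E_{\rm grad}$ it is of the form $\nabla_\xi j(x,\xi)$.
\end{proposition}

\pf We fix a network as in Proposition~\ref{network}. Resolvents are contractions, so it
suffices to achieve \eqref{fit}, with an arbitrarily small error, for a pair
$(\wt U,U^\sharp)$ with $\wt U$ close to $U^\flat$ in $L^1$.

\smallskip
{\it Step 1: the graph.} Adding small boxes with null force, we may assume that each point
occurring in the elements is the value of some box. We discard terms with $d=0$. An element
of kind (E1) or (E2), with coefficient $c$, gives an edge $e$ from a box of value $y$ to a
box of value $z$. We set $f_e=cf$, and say that $e$ exerts the force $f_e$ on its head and
$-f_e$ on its tail. An element of kind (E3) gives a cycle of edges. For these we set
$f_e=c\,d_e$, and say that $e$ exerts $f_e$ on its head only. In all cases $d_e$ is the value
at the head minus the value at the tail.

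At each box, subtract the exerted forces from $F_\alpha$. The remainders sum to zero over
the boxes that share a value. We cancel them by further edges between such boxes, which
exert opposite forces $\pm f_e$ on their ends. We call these edges {\it neutral;\/} for them
$d_e=0$. The total force exerted on each $Q_\alpha$ is now $F_\alpha$.

\smallskip
{\it Step 2: the wires.} We represent each edge $e$ by a simple polygonal arc
$\Gamma_e\subset\Omega$ that joins the centers of its two boxes. It leaves the first box
once, enters the second one once, and meets no other box. We choose the arcs of each cycle
of kind (E3) so that they form a loop that is contractible in $\Omega$. As $N\ge3$, after a
small perturbation the arcs meet only at their endpoints.

Let $W_e$ be the $r$-neighborhood of $\Gamma_e$, with $r$ small. On $\Gamma_e$ we select a
straight segment away from the boxes and the corners, with length $\ell_e$ and direction
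${\bf n}_e$. Let $Z_e\subset W_e$ be the corresponding cylinder. Let $\chi_e:W_e\to[0,1]$
equal $0$ before $Z_e$ and $1$ after $Z_e$, with $\nabla\chi_e={\bf n}_e/\ell_e$ in $Z_e$.
We set
\[
\wt U=y_\alpha\ \text{ in }Q_\alpha,\qquad
\wt U=y_{{\rm tail}(e)}+\chi_ed_e\ \text{ in }W_e.
\]
We extend $\wt U$ to a Lipschitz-continuous function that has the same bounds and vanishes
outside a thin neighborhood of these sets. If $r$ and this neighborhood are small, so is
$\|\wt U-U^\flat\|_1$.

\smallskip
{\it Step 3: the fluxes.} We fix a nonnegative mollifier of radius $r$. Let $\rho_\alpha$ be
the mollified Dirac mass at the center of $Q_\alpha$, and $\tau_e$ be the mollified unit
tangent measure of $\Gamma_e$. Then $\tau_e$ vanishes outside $W_e$,
$\tau_e=|\tau_e|{\bf n}_e$ in $Z_e$, and
\[
\begin{split}
&-\nabla\cdot\tau_e=\rho_{{\rm head}(e)}-\rho_{{\rm tail}(e)},\\
&-\nabla\cdot(d_{e,i}\chi_e\tau_e)=d_{e,i}\,\rho_{{\rm head}(e)}-\tau_e\cdot\nabla\wt u_i.
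\end{split}
\]
Let $\sigma_e=\chi_e\tau_e$ for the edges of kind (E3), and $\sigma_e=\tau_e$ for the other
ones. Let $b$ be the sum of the fields $c\,\tau_e$ over the edges of kind (E3). Each of their
loops bounds a polyhedral $2$-chain in $\Omega$. Mollifying these chains, by Stokes' theorem
we get a smooth skew-symmetric matrix field $K$, compactly supported in $\Omega$, such that
$-\nabla\cdot(K\nabla v)=b\cdot\nabla v$ for all $v\in H^1(\Omega)$. If there is no cycle,
we take $K=0$.

Solving a Neumann problem in each box, we also get fields $J_i^0\in L^2(\Omega)^N$,
supported in the boxes, with
$-\nabla\cdot J_i^0=\sum_\alpha F_{\alpha,i}(1_{Q_\alpha}/|Q_\alpha|-\rho_\alpha)$. Then
\[
J_i=J_i^0+\sum_ef_{e,i}\,\sigma_e+K\nabla\wt u_i
\qquad\text{fulfills}\qquad-\nabla\cdot J_i=u_i^\sharp.
\]

\smallskip
{\it Step 4: the law.} Let $Z$ be the union of the cylinders of the non-neutral edges, and
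$\Omega_0$ be the subset of $\Omega\setminus Z$ where $\nabla\wt U=0$. By construction
$J_i=K\nabla\wt u_i$ a.e.\ outside $Z\cup\Omega_0$. For $\delta>0$ we set
\[
\gamma(x,s,\xi)=K(x)\xi+\begin{cases}
\xi/\delta&\text{in }\Omega_0,\\
\delta\xi+c\,|\sigma_e(x)|\,g_e(x,s,\xi)&\text{in }Z_e\subset Z,\\
\delta\xi&\text{elsewhere.}
\end{cases}
\]
Here $c$ is the coefficient of the element to which $e$ belongs. For the kinds (E1), (E2)
and (E3) we respectively set
\[
g_e=\ell_e\,\theta\Big(\min_{i\in B}|s-\wt u_i(x)|\Big)\,\xi,\qquad
g_e=\beta(\ell_e\,\xi\cdot{\bf n}_e)\,{\bf n}_e,\qquad g_e=\ell_e\,\xi.
\]
It remains to define $\theta$. By the condition in (E1), there is $\eta>0$ such that
$|\wt u_i-\wt u_j|\ge3\eta$ in every cylinder of that kind, for $i\in B$ and $j\notin B$.
We take a Lipschitz-continuous $\theta$ with values in $[0,1]$, equal to $1$ in $[0,\eta]$
and to $0$ in $[2\eta,+\infty[$.

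The law $\gamma$ is admissible. It fulfills \eqref{band} for each $\wt u_i$, with $\eta$
independent of $\delta$. In $Z_e$ we have $\nabla\wt u_i=d_{e,i}{\bf n}_e/\ell_e$, whence
$c\,g_e(x,\wt u_i,\nabla\wt u_i)=f_{e,i}{\bf n}_e$. Therefore
\[
\gamma(x,\wt u_i,\nabla\wt u_i)-J_i=\delta\nabla\wt u_i\qquad\text{a.e.\ outside }\Omega_0,
\]
and there $\gamma$ is strongly monotone with constant $\delta$. In $\Omega_0$ the same
difference equals $-J_i$, and the constant is $1/\delta$. By \eqref{gap},
\[
\int_\Omega G_\gamma(x,\wt u_i;\nabla\wt u_i,J_i)\,dx
\le\frac\delta4\int_\Omega\big(|\nabla\wt u_i|^2+|J_i|^2\big)\,dx.
\]
Lemma~\ref{fitz} then shows that
$({\rm Id}+A_\gamma)^{-1}(\wt u_i+u_i^\sharp)\to\wt u_i$ in $L^1(\Omega)$ as $\delta\to0$.

For $\E_{\rm mon}$ and $\E_{\rm grad}$ the law has the required form. For $\E_{\rm heat}$ it
reads $a(x,s)\xi$, with $a$ constant near $\partial\Omega$. After fixing $\delta$, we
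mollify $a$ in $(x,s)$. As the $\wt u_i$ are Lipschitz-continuous, \eqref{band} persists with
$\eta/2$ in place of $\eta$, and $a(\cdot,\wt u_i)$ is just replaced by a mollification of
itself. The integral of $G_\gamma=|J_i-a\nabla\wt u_i|^2/(4a)$ then changes arbitrarily
little, by dominated convergence. \qd

\section{The closure theorems}\label{sec.clos}

We can now identify the limits of semi-monotone, monotone and variational diffusions.

\begin{theorem}[Closure of quasilinear diffusion]\label{main}
Let $N\ge3$, and $A$ be an m-accretive operator in $L^1(\Omega)$. The following statements
are equivalent: 

(a) $A_{\gamma_n}\to A$ for some sequence of admissible laws;

(b) $A_{\gamma_n}\to A$ for some sequence of heat laws;

(c) $A$ is submodular.

\noindent Moreover, (a) holds with laws independent of $s$ if and only if $A$ is submodular
and invariant.
\end{theorem}

\pf If (a) holds, each pair of $A$ is a limit of pairs of $A_{\gamma_n}$, and each such limit
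belongs to $A$. So \eqref{S1}, \eqref{S2} and invariance pass to the limit. By
Proposition~\ref{necess}, this gives (c) and the necessity in the last assertion.

Let (c) hold, and $\{f_i\}$ be a sequence of bounded functions that is dense in
$L^1(\Omega)$. The functions $u_i=({\rm Id}+A)^{-1}f_i$ and $u_i^*=f_i-u_i$ are bounded. By
Propositions~\ref{compatible} and \ref{realize}, for each $n$ there is a heat law $\gamma_n$
such that
\[
\|({\rm Id}+A_{\gamma_n})^{-1}f_i-({\rm Id}+A)^{-1}f_i\|_1\le1/n\qquad(i=1,\dots,n).
\]
As resolvents are contractions, (b) follows. Obviously (b) entails (a). If $A$ is invariant,
the same argument applies with $\E_{\rm mon}$. \qd

\head{Convex integral functionals.}
By a {\it diffusion functional\/} we mean a functional on $L^2(\Omega)$ that equals
$\int_\Omega j(x,\nabla u)\,dx$ in $H^1(\Omega)$ and $+\infty$ elsewhere, where $j(x,0)=0$
and $\nabla_\xi j$ is admissible. A matrix is {\it doubly substochastic\/} if its entries
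are nonnegative, and the sums along its rows and columns do not exceed $1$.

\begin{theorem}[Closure of diffusion functionals]\label{mosco}
Let $N\ge3$. A functional ${\cal F}:L^2(\Omega)\to[0,+\infty]$ is a Mosco-limit of diffusion
functionals if and only if it is convex and lower semicontinuous, ${\cal F}(0)=0$, and
\begin{equation}\label{contr}
\sum_{i=1}^k{\cal F}\big(\Theta_i(u_1,\dots,u_k)\big)\le\sum_{i=1}^k{\cal F}(u_i)
\end{equation}
for all $k$, all $u_i\in L^2(\Omega)$, and all Lipschitz-continuous $\Theta:\R^k\to\R^k$
whose Jacobian is doubly substochastic a.e.
\end{theorem}

\pf Let $\Theta$ be smooth. As $j(x,\cdot)$ is convex, nonnegative and vanishes at $0$,
\[
\sum_ij\Big(x,\sum_l\partial_l\Theta_i(U)\nabla u_l\Big)
\le\sum_{i,l}\partial_l\Theta_i(U)\,j(x,\nabla u_l)\le\sum_lj(x,\nabla u_l).
\]
So diffusion functionals fulfill \eqref{contr}. Using recovery sequences on the right and
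the lower bound on the left, the inequality passes to Mosco-limits. It extends to
Lipschitz-continuous $\Theta$ by mollification and lower semicontinuity. The other conditions
are clearly necessary.

Conversely, let ${\cal F}$ be as stated. Let $\{f_i\}$ be bounded functions that are dense in
$L^2(\Omega)$, and set $u_i=({\rm Id}+\partial{\cal F})^{-1}f_i$, $u_i^*=f_i-u_i$. By
\eqref{contr} with $k=1$, truncations do not increase ${\cal F}$. As $u_i$ is the unique
minimizer of ${\cal F}+\frac12\|\cdot-f_i\|_2^2$, it is therefore bounded.

Fix $k$, and let $\Phi$ be dual to $\E_{\rm grad}$. By \eqref{hyper},
$\Theta={\rm Id}-t\Phi^\eps$ is allowed in \eqref{contr} for small $t>0$. Since
$u_i^*\in\partial{\cal F}(u_i)$,
\[
0\ge\sum_{i=1}^k\big[{\cal F}(\Theta_i(U))-{\cal F}(u_i)\big]
\ge-t\int_\Omega U^*\cdot\Phi^\eps(U)\,dx.
\]
This is \eqref{smoothcompat}, so $(U,U^*)$ is compatible with $\E_{\rm grad}$.

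Proposition~\ref{realize} now provides diffusion functionals ${\cal F}_n$ such that
$({\rm Id}+\partial{\cal F}_n)^{-1}f_i\to u_i$ in $L^1(\Omega)$ for every $i$. These
functions are bounded by $\|f_i\|_\infty$, so they also converge in $L^2(\Omega)$. By density
the resolvents converge on the whole of $L^2(\Omega)$. Moreover ${\cal F}_n$ and ${\cal F}$
attain the minimum $0$ at the origin. By Attouch's theorem \cite[Theorem~3.66]{At}, these two
facts yield the Mosco-convergence of ${\cal F}_n$ to ${\cal F}$. \qd

\begin{remarks}\rm
(i) Consider a linear semigroup in $L^1(\Omega)$ that preserves positivity, constants and
integrals. By Jensen's inequality it is the flow of a submodular operator. For instance,
transport by a smooth divergence-free field tangent to $\partial\Omega$ is a limit of
isotropic equations $D_tu=\nabla\cdot(a_n(x,u)\nabla u)$, although it dissipates nothing.

(ii) The closures do not grow if one adds operators that are themselves limits of
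admissible ones, like the $p$-Laplacian or the operator of the Stefan problem.

(iii) The necessity parts hold for every $N\ge1$. We do not determine the closures for
$N\le2$, nor those that correspond to prescribed constants of ellipticity. \hfill$\Box$
\end{remarks}

\section{Structural compactness and long memory}\label{sec.mem}

In this section we make no assumption of convergence. We let the initial datum vanish, and
regard a flow as the mapping $h\mapsto S_Ah$. We set $X=\Omega\times{}]0,1[$, and identify
functions on $\Omega$ with functions on $X$ that do not depend on the second variable
$\zeta$.

\begin{theorem}[Structural compactness and identification of the limit]\label{compact}\

(i) Let $N\ge1$, and $\{\gamma_n\}$ be any sequence of admissible laws. Then there exist a
subsequence and a submodular operator $A$ in $L^1(X)$ such that, whenever $h_n\to h$ in
$L^1(0,T;L^1(\Omega))$,
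\begin{equation}\label{weaklim}
(S_{A_{\gamma_n}}h_n)(t)\rightharpoonup\int_0^1(S_Ah)(t)\,d\zeta
\quad\text{weakly in }L^1(\Omega),\ \forall t\in[0,T].
\end{equation}
If the $\gamma_n$ do not depend on $s$, then $A$ is invariant.

(ii) Conversely, let $N\ge3$ and $A$ be any submodular operator in $L^1(X)$. Then
\eqref{weaklim} holds for a suitable sequence of heat laws. If $A$ is invariant, it also
holds for a suitable sequence of admissible laws independent of $s$.
\end{theorem}

\pf The solution operators are nonexpansive. In both parts it thus suffices to take
$h_n=h$, with $h$ in a dense set.

(i) Let $A_n=A_{\gamma_n}$. We consider bounded sequences $f=\{f_n\}$ in
$L^\infty(\Omega)$. Let ${\cal S}$ be the smallest algebra over the rationals of such
sequences that contains the constant sequences $1,x_1,\dots,x_N$, and is stable under
\[
\{f_n\}\mapsto\{({\rm Id}+\lambda A_n)^{-1}f_n\}\qquad\text{for all rational }\lambda>0.
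\]
This algebra is countable. The mapping $x\mapsto(f_n(x))_{f\in{\cal S}}$ carries the Lebesgue
measure of $\Omega$ to a measure on a fixed countable product $Y$ of compact intervals. Along
a subsequence these measures converge weakly star to a measure $m$. Let $\bar f$ be the
coordinate of $Y$ with index $f$. Then
\begin{equation}\label{young}
\int_\Omega g(f^1_n,\dots,f^p_n)\,dx\to\int_Yg(\bar f^1,\dots,\bar f^p)\,dm
\qquad\forall g\in C^0(\R^p),\ \forall f^1,\dots,f^p\in{\cal S}.
\end{equation}
Hence $f\mapsto\bar f$ respects sums and products $m$-a.e. By the Stone-Weierstrass theorem
its range is dense in $L^1(Y)$. The mapping $\pi=(\bar x_1,\dots,\bar x_N)$ carries $m$ to
the Lebesgue measure of $\Omega$. Let $E:L^1(Y)\to L^1(\Omega)$ be the conditional
expectation given $\pi$. Testing by polynomials in \eqref{young}, we get
$f_n\rightharpoonup E\bar f$ for all $f\in{\cal S}$.

Let $\bar A$ be the closure in $L^1(Y)^2$ of
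\[
\{(\bar u,\bar v):u,v\in{\cal S},\ v_n\in A_n(u_n)\ \forall n\}.
\]
By \eqref{young} and Proposition~\ref{necess}, $\bar A$ fulfills \eqref{S2}. Constants are
stationary, and $\bar A$ is invariant if all $A_n$ are. The range of ${\rm Id}+\bar A$ is
closed and contains every $\bar f$. So $\bar A$ is submodular.

Let $h$ be a step function of time, whose values are polynomials with rational coefficients.
For a rational time step, each iterate of the Euler scheme for $(A_n,h)$ defines an element
$u\in{\cal S}$, and $\bar u$ is the corresponding iterate for $(\bar A,h\circ\pi)$. As the
step vanishes, the schemes converge uniformly with respect to $n$. Indeed, together they form
the Euler scheme of the single m-accretive operator $\prod_nA_n$ in
$\ell^\infty(L^1(\Omega))$. It follows that
$(S_{A_n}h)(t)\rightharpoonup E\,[S_{\bar A}(h\circ\pi)(t)]$.

Finally we let $\bar A$ act separately on each slice of $Y\times{}]0,1[$. This operator is
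still submodular, and has the same flows for our sources. The conditional measures of
$Y\times{}]0,1[$ over $\Omega$ have no atoms. By Rokhlin's theorem, this space is therefore
isomorphic to $X$ via a mapping that commutes with the projections onto $\Omega$. We define
$A$ by transport.

(ii) We partition $\Omega$ by the dyadic cubes of side $2^{-n}$. Let $\sigma_n:\Omega\to X$
be an isomorphism of measure spaces that maps each cell $Q$ onto $Q\times{}]0,1[$. It
transports $A$ to a submodular operator $B_n$ in $L^1(\Omega)$, and
$S_{B_n}(h\circ\sigma_n)=(S_Ah)\circ\sigma_n$. By approximation with continuous functions,
$h\circ\sigma_n\to h$ in $L^1$ if $h$ does not depend on $\zeta$. Similarly
$w\circ\sigma_n\rightharpoonup\int_0^1w\,d\zeta$ for any $w\in L^1(X)$. So \eqref{weaklim}
holds with $B_n$ in place of $A_{\gamma_n}$.

Let $\{h^i\}$ be a dense sequence of sources. By Theorem~\ref{main} we can select a law
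$\gamma_n$ of the required kind, such that $S_{A_{\gamma_n}}h^i$ and $S_{B_n}h^i$ differ by
at most $1/n$ in $C^0([0,T];L^1(\Omega))$ for $i\le n$. This gives \eqref{weaklim}. \qd

\begin{remarks}\rm
(i) Memory does occur. Let $A$ act as the Neumann Laplacian $-\Delta_x$ for $\zeta<1/2$, and
vanish for $\zeta>1/2$. The limit in \eqref{weaklim} is then
$\frac12\int_0^t(e^{(t-s)\Delta}+{\rm Id})h(s)\,ds$, whose kernel is not a semigroup.

(ii) A very weak coerciveness excludes memory, with no upper bound. Assume that
$\gamma_n(x,s,\xi)\cdot\xi\ge c|\xi|-C$, with $c>0$ and $C$ independent of $n$. For bounded
$f$, the functions $({\rm Id}+A_{\gamma_n})^{-1}f$ are then bounded in $W^{1,1}(\Omega)$.
Along a subsequence the resolvents thus converge strongly to a contraction $R$. Therefore
$A_{\gamma_n}\to\{(Rf,f-Rf):f\in L^1(\Omega)\}$, which is a submodular operator on $\Omega$
itself. \hfill$\Box$
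\end{remarks}

\section{No finite number of solutions suffices}\label{sec.inf}

In this section we show that the integer $k$ in \eqref{S2} cannot be bounded. The
obstruction comes from finite projective planes.

Let $k\ge2$, and $q\ge6\cdot4^k$ be a prime. Let $P$ and $\Lambda$ be the sets of points and
of lines of the projective plane over the field with $q$ elements. Then $|P|=|\Lambda|$, and
each point lies on $q+1$ lines. The rank ${\rm rk}(S)\in\{0,1,2,3\}$ of $S\subset P$ is the
dimension of its linear span. It is a submodular function.

Let $V$ be the set of all subsets of $\Lambda$. We identify each point with the set of lines
through it, so that $P\subset V$. For $\ell\in\Lambda$ we set $Z_\ell=\{v\in V:\ell\in v\}$;
thus $Z_\ell\cap P=\ell$. Let ${\cal C}_k$ be the polyhedral cone of the functions
$G:2^V\to\R$ that are sums of submodular functions, each of which depends on at most $k$
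elements of $V$.

\begin{lemma}\label{plane}
No $G\in{\cal C}_k$ fulfills
\begin{equation}\label{system}
G(Z)\ge{\rm rk}(Z\cap P)\quad\forall Z\subset V,\qquad
G(Z_\ell)\le2\quad\forall\ell\in\Lambda.
\end{equation}
\end{lemma}

\pf Let $G=\sum g$ fulfill \eqref{system}. We may assume that each summand $g$ is
nonnegative. Indeed $\sum\wh g$ attains its minimum over the positive orthant at the origin,
so there are vectors $m_g\in\partial\wh g(0)$ with $\sum m_g\ge0$. Each $m_g$ is supported
on the elements on which $g$ depends. We replace $g(Z)$ by $g(Z)-m_g\cdot1_Z\ge0$, and split
the remainder into nonnegative functions of one element.

Let us write $Z_{\ell\ell'\ell''}=Z_\ell\cap Z_{\ell'}\cap Z_{\ell''}$. By submodularity and
\eqref{system}, $G(Z_{\ell'}\cap Z_{\ell''})\le2+2-3=1$ for $\ell'\ne\ell''$. If $\ell$
misses the point $\ell'\cap\ell''$, then $G(Z_{\ell\ell'\ell''})\le1+2-3=0$. In this case
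\begin{equation}\label{zero}
g(Z_{\ell\ell'\ell''})=0\qquad\text{for every summand }g.
\end{equation}
On the other hand $G(Z_{\ell\ell'\ell''})\ge1$ if the three lines have a common point.

We say that $g$ {\it sees\/} the point $p$ if $g(Z_{\ell\ell'\ell''})>0$ for some three
distinct lines through $p$. We color each line $\ell$ by the trace of $Z_\ell$ on the
elements on which $g$ depends. There are at most $2^k$ colors, and
$g(Z_{\ell\ell'\ell''})$ only depends on the three colors. If $g$ sees $p$ by means of
$\ell,\ell',\ell''$, then by \eqref{zero} all lines with the color of $\ell$ or of $\ell'$
pass through $p$. These two colors thus determine $p$. Hence $g$ sees at most $4^k$ points.

As $g$ is submodular and nonnegative,
$g(Z_{\ell\ell'\ell''})\le g(Z_\ell)+g(Z_{\ell'})+g(Z_{\ell''})$. Averaging over the triples
of distinct lines through $p$, we get
\[
1\le\frac3{q+1}\sum_{g\text{ sees }p}\ \sum_{\ell\ni p}g(Z_\ell).
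\]
Summing over $p$, we conclude that
\[
|P|\le\frac{3\cdot4^k}{q+1}\sum_{\ell\in\Lambda}G(Z_\ell)\le\frac{6\cdot4^k}{q+1}\,|P|<|P|,
\]
a contradiction. \qd

\begin{lemma}\label{map}
There exists a mapping $\Theta:L^1(0,1)\to L^1(0,1)$, with $\Theta0=0$ and
$\Theta(f+c)=\Theta f+c$ for constants $c$, such that
\begin{equation}\label{good}
\int_0^1\wh\phi(\Theta f_1,\dots,\Theta f_k)\le\int_0^1\wh\phi(f_1,\dots,f_k)
\end{equation}
for all submodular $\phi$ on $\{1,\dots,k\}$ and all $f_i$, whereas
\begin{equation}\label{bad}
\int_0^1\wh{\rm rk}(\Theta F)>\int_0^1\wh{\rm rk}(F)
\end{equation}
for some family $F=(f_p)_{p\in P}$. Here $\Theta F=(\Theta f_p)_{p\in P}$.
\end{lemma}

\pf By Lemma~\ref{plane} and Farkas' lemma, there are weights $w_Z\ge0$ for nonempty
$Z\subset V$, and $w_\ell\ge0$, such that
\begin{gather}
\sum_Zw_ZG(Z)\le\sum_\ell w_\ell G(Z_\ell)\qquad\forall G\in{\cal C}_k,\label{F1}\\
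\sum_Zw_Z\,{\rm rk}(Z\cap P)>\sum_\ell w_\ell\,{\rm rk}(\ell).\label{F2}
\end{gather}
We regard them as measures $w$ on $Y=\{Z:w_Z>0\}$ and on $\Lambda$. For $v\subset\Lambda$ let
$\vartheta v=\{Z\in Y:v\in Z\}$. We apply \eqref{F1} to $\pm1_{\{v\in Z\}}$ and to
$1_{\{v\in Z,\,v'\notin Z\}}$. This shows that $\vartheta$ preserves the measure and
inclusions. Thus $\vartheta\emptyset=\emptyset$, and $\vartheta\Lambda=Y$ since each
$Z\in Y$ is nonempty. We normalize the common total mass to $1$.

For $f:\Lambda\to\R$ we define $\vartheta f:Y\to\R$ by $\{\vartheta f>s\}=\vartheta\{f>s\}$.
Next we apply \eqref{F1} to $G(Z)=\phi(\{i:\{f_i>s\}\in Z\})$, and integrate with respect to
$s$. By \eqref{choquet}, this gives the analogue of \eqref{good} for $\vartheta$. If $f_p$ is
the characteristic function of the set of lines through $p$, then \eqref{F2} is the analogue
of \eqref{bad}.

Finally we represent $\Lambda$ and $Y$ by two partitions of $]0,1[$ into intervals of lengths
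$w_\ell$ and $w_Z$. We obtain $\Theta$ by averaging over the first partition and then
applying $\vartheta$. Lines of null weight play no role, as $\vartheta$ preserves the measure
and inclusions. By Jensen's inequality, averaging does not increase $\int\wh\phi$. \qd

\begin{theorem}\label{infinite}
For every $k\ge2$ there exists a Lipschitz-continuous invariant operator
$A:L^1(\Omega)\to L^1(\Omega)$ with the following properties.

(i) It fulfills \eqref{S1}, and it fulfills \eqref{S2} for all families of at most $k$ pairs.

(ii) There is no sequence of admissible laws such that
$(S_{A_{\gamma_n}}h)(t)\rightharpoonup(S_Ah)(t)$ weakly in $L^1(\Omega)$ for all $h$ and $t$.
\end{theorem}

\pf After normalizing the measure, we identify $\Omega$ with two copies of $]0,1[$. We set
$\Pi(v,w)=(w,\Theta v)$ and $A={\rm Id}-\Pi$. Then $\Pi$ fulfills the analogue of
\eqref{good}. In particular it is nonexpansive, so \eqref{S1} follows from the contraction
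principle. If $u_i^*=A(u_i)$, then $(1+\lambda)U=(U+\lambda U^*)+\lambda\Pi U$. By
subadditivity and \eqref{good}, we get (i).

By \eqref{flowineq} and the weak lower semicontinuity of convex integrals, any weak limit of
diffusions with null initial data fulfills
\[
\int_\Omega\wh{\rm rk}(U(t))\le\int_0^t\!\!\int_\Omega\wh{\rm rk}(H).
\]
Suppose that $S_A$ has this property. We take $H=\eps^{-1}1_{]0,\eps[}(t)\,(F,0)$, with $F$
as in \eqref{bad}, and let $\eps\to0$. As $A$ is Lipschitz-continuous, the solutions converge
to the unforced ones with $U(0)=(F,0)$. So these fulfill
$\int_\Omega\wh{\rm rk}(U(t))\le\int_0^1\wh{\rm rk}(F)$. But
$U(t)=((1-t)F,\,t\,\Theta F)+O(t^2)$ in $L^1$, whence
\[
\int_\Omega\wh{\rm rk}(U(t))
=(1-t)\int_0^1\wh{\rm rk}(F)+t\int_0^1\wh{\rm rk}(\Theta F)+O(t^2).
\]
For small $t>0$ this contradicts \eqref{bad}. \qd

By invariance, the resolvents of this operator do not increase $\int_\Omega(u-v-c)^+$, for
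any constant $c$. It is thus completely accretive in the sense of \cite{BC}.

\head{A nonlinear Dirichlet form outside the closure.}
We conclude with an explicit example, whose combinatorial part is due to \cite{ZCJ}. On the
subsets of $\{1,2,3,4\}$, let $\phi$ equal $0$ at the empty set and at the whole set, $2$ at
$\{3,4\}$, and $1$ otherwise. This function is submodular. Let $\Omega_1,\dots,\Omega_4$ be
a partition of $\Omega$ into sets of positive measure, and set
\[
{\cal F}(u)=\wh\phi(y)\quad\text{if }u=\sum_py_p1_{\Omega_p},\qquad
{\cal F}(u)=+\infty\quad\text{otherwise.}
\]

\begin{proposition}
The gradient flow of ${\cal F}$ preserves the order and is nonexpansive in
$L^\infty(\Omega)$; that is, ${\cal F}$ is a nonlinear Dirichlet form in the sense of
\cite{CG}. However ${\cal F}$ is not a Mosco-limit of diffusion functionals.
\end{proposition}

\pf By \eqref{choquet}, ${\cal F}(u\vee v)+{\cal F}(u\wedge v)\le{\cal F}(u)+{\cal F}(v)$ and
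${\cal F}(u+c)={\cal F}(u)$. So the resolvents preserve the order and commute with the
addition of constants. This gives the first assertion.

Let $\vartheta$ map each $S\subset\{1,\dots,5\}$ to $\{1,\dots,|S|\}$, with the following
exceptions (we omit braces and commas):
\[
\begin{split}
&3\mapsto2,\qquad4\mapsto2,\qquad12\mapsto13,\qquad34\mapsto23,\\
&135\mapsto124,\qquad245\mapsto125,\qquad1245\mapsto1235,\qquad2345\mapsto1235.
\end{split}
\]
This mapping preserves cardinality and inclusions. We define $\Theta:\R^5\to\R^5$ by
$\{\Theta y>s\}=\vartheta\{y>s\}$. It is continuous, and permutes the coordinates in each
region where their order is fixed. It is therefore allowed in \eqref{contr}.

Let $u_1,\dots,u_5$ be the characteristic functions of the unions of the $\Omega_p$ with
indices $13$, $23$, $14$, $24$, $12$. The components of $\Theta(U)$ then correspond to $123$,
$124$, $34$, $1$, $2$. So \eqref{contr} would read $6\le5$. \qd

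\end{document}
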